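\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}
\usepackage[margin=1.3in]{geometry}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fb}{\mathfrak{b}}

\begin{document}

\title{Finite generation of K-semistable valuations at infinity}
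\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a klt affine Calabi--Yau variety, and let $v_0$ be a bounded negative valuation on $X$ satisfying the valuative criterion for K-semistability at infinity. We show that $v_0$ is quasi-monomial, that its graded ring is finitely generated, and that it degenerates $X$ to a K-semistable log Fano cone. This answers a question of Y.~Wu, which was open even for divisorial valuations. More generally, $v_0$ is finitely generated with a klt degeneration whenever it satisfies an $\alpha$-invariant inequality with a positive constant. No Fano type compactification of $X$ is assumed: one is constructed in the proof.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
All varieties are defined over $\CC$. Donaldson and Sun \cite{DS17} showed that tangent cones of limits of K\"ahler--Einstein manifolds are obtained by a two-step algebraic degeneration, whose first step is given by a valuation. For the tangent cone at a point, this step now has a complete algebraic theory. A K-semistable valuation centered at a klt singularity, that is, a minimizer of the normalized volume of \cite{Li18}, is quasi-monomial \cite{Xu20}, is finitely generated \cite{XZ25}, and degenerates the singularity to a K-semistable log Fano cone \cite{LX18}.

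For the tangent cone at infinity of a complete Calabi--Yau metric with Euclidean volume growth, the valuation records growth rates of functions and takes negative values, see \cite{SZ23}. It is no longer unique, already on $\CC^n$ \cite{YLi19, CR21, Sze19}. Jonsson and Wu \cite{JW26} developed the algebraic theory of such degree functions, and Wu \cite{Wu26} defined their K-semistability by a valuative inequality. In this paper we prove that this inequality alone produces the degeneration.

Let $X=\Spec R$ be an \emph{affine Calabi--Yau variety} of dimension $n\ge 2$, i.e.\ a klt affine variety with a nowhere vanishing $l$-canonical form $\Omega$. The form defines a log discrepancy function $A$ on valuations of $\CC(X)$, with $A(\ord_E)=1+\frac1l\ord_E(\Omega)$. Let $v_0$ be a \emph{bounded negative} valuation. This means that
\[
\deg f:=-v_0(f),\qquad f\in R\setminus\{0\},
\]
is comparable to the order of the pole of $f$ along the boundary of a compactification. Assume that $A(v_0)<0$, and rescale so that $A(v_0)=-1$. Put $R_\lambda=\{f\in R:\deg f\le\lambda\}$. For a valuation $v$ with $A(v)<\infty$, choose a basis $(f_i)$ of $R_m$ compatible with both $v_0$ and $v$, and set
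\begin{equation}\label{eq:S}
S_m(v)=\frac{\sum_i v(f_i)}{\sum_i\deg f_i},\qquad S(v)=\lim_{m\to\infty}S_m(v).
\end{equation}
Following \cite{Wu26}, we say that $v_0$ is \emph{K-semistable} if $A(v)\ge S(v)$ for all such $v$ that are centered at infinity.

If the graded ring $\gr_{v_0}R$ is finitely generated, then $X_0=\Spec\gr_{v_0}R$ is an affine cone with a possibly irrational Reeb vector field $\xi_0$. If $X_0$ is also klt, then $(X_0,\xi_0)$ is K-semistable in the sense of \cite{CS18} exactly when $v_0$ is \cite[Theorem B]{Wu26}. In the introduction of \cite{Wu26}, Wu asks whether every K-semistable valuation is finitely generated, and notes that this is unclear even for divisorial valuations. The closest earlier result is \cite[Theorem C]{Wu26}. It gives finite generation under two further hypotheses: $v_0$ is quasi-monomial, and $X$ has a log Fano type compactification whose boundary divisor $E$ satisfies
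\[
\sup_{f\in R\setminus\CC}\frac{\ord_E(f)}{v_0(f)}\cdot\sup_{f\in R\setminus\CC}\frac{v_0(f)}{\ord_E(f)}\le 1-\frac1{A(\ord_E)}.
\]

The following theorem removes both hypotheses.

\begin{thm}\label{main}
Let $v_0$ be a K-semistable bounded negative valuation on an affine Calabi--Yau variety $X=\Spec R$. Then $v_0$ is quasi-monomial, $\gr_{v_0}R$ is finitely generated, and $(X_0,\xi_0)$ is a K-semistable log Fano cone.
\end{thm}

Together with \cite[Theorem A]{Wu26}, this shows that $v_0$ is monomial with respect to the boundary of a dlt log Fano compactification of $X$.

Finite generation holds under a weaker assumption. For a valuation $v$, let $T(v)$ be the least number $T\ge0$ such that $v(f)\ge -T\deg f$ for all nonzero $f\in R$. Consider the inequality
\begin{equation}\label{eq:alpha}
A(v)+T(v)\ \ge\ \alpha\left(T(v)+\frac{v(g)}{\deg g}\right)
\end{equation}
for all divisorial valuations $v$ of $\CC(X)$ and all $g\in R\setminus\CC$. The best constant $\alpha$ is an analog of Tian's $\alpha$-invariant.

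\begin{thm}\label{criterion}
Let $v_0$ be a bounded negative valuation with $A(v_0)=-1$, and assume that \eqref{eq:alpha} holds for some $\alpha>0$.
\begin{enumerate}[(1)]
\item There are a klt Fano compactification $V$ of $X$ with irreducible boundary $E$, and an lc pair $(V,\Gamma)$ with $\Gamma\ge E$ and $q(K_V+\Gamma)\sim0$, such that $v_0$ is an lc place of $(V,\Gamma)$. The positive integer $q$ depends only on $n$ and $l$. In particular, $v_0$ is quasi-monomial.
\item The ring $\gr_{v_0}R$ is finitely generated, and $X_0$ is klt.
\end{enumerate}
\end{thm}

We will show that K-semistable valuations satisfy \eqref{eq:alpha} with $\alpha=1/n$, and that this constant is optimal.

The new difficulty at infinity is that no Fano type model is given. On an arbitrary compactification, the boundaries produced by basis type divisors may have negative coefficients, so the known theorems on complements and finite generation do not apply. Our strategy is to look at divisors $E_m$ computing a log canonical threshold of the linear system $R_m$. Inequality \eqref{eq:alpha} forces their degree functions, suitably rescaled, to converge to $\deg$ uniformly on $R$. Each $E_m$ with $m\gg0$ is then the boundary of a Fano compactification. Birkar's theorem \cite{Bir19} provides complements of bounded index on these compactifications, defined by functions $F_m\in R$ whose degrees converge. As the set of degrees is discrete, $v_0$ itself is an lc place of these complements for large $m$. The same argument with an extra boundary divisor gives a special complement in the sense of Liu, Xu and Zhuang \cite{LXZ22}, and their theorem gives finite generation.

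The use of bounded complements to prove quasi-monomiality goes back to \cite{Xu20, BLX22}. Special complements were first used at infinity in \cite{Wu26}.

\subsection*{Organization} Section \ref{sec:background} fixes notation and states the results from birational geometry that we use. In Section \ref{sec:approx} we prove uniform approximation results for $S$ and $T$. In Section \ref{sec:alpha} we deduce \eqref{eq:alpha} from K-semistability. Section \ref{sec:complements} constructs the compactifications and the complements. Theorems \ref{main} and \ref{criterion} are proved in Section \ref{sec:fg}.

\section{Background}\label{sec:background}

\subsection{Valuations and log discrepancies}
Fix a normal projective compactification $\bar X$ of $X$, and an effective very ample Cartier divisor $L$ with support $\bar X\setminus X$. A \emph{model} is a smooth projective variety $Z$ with a birational morphism to $\bar X$. The pullback of $L$ to $Z$ is again denoted by $L$. It is big and base point free. On any normal variety $Z$ birational to $X$, we represent the canonical class by the $\QQ$-divisor
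\[
K_Z=\tfrac1l\dv_Z(\Omega).
\]

Valuations are real valuations of $\CC(X)$ that are trivial on $\CC$. A valuation $v$ is \emph{centered at infinity} if $v(L)>0$, and is centered on $X$ otherwise. It is \emph{divisorial} if it is a positive multiple of $\ord_E$ for a prime divisor $E$ on a model, and we often write $E$ for $\ord_E$. If $A_Z$ is the log discrepancy function of a model $Z$, as defined in \cite{JM12}, then
\[
A(v)=A_Z(v)+v(K_Z)
\]
does not depend on $Z$. Let $\Val$ be the set of valuations with $A(v)<\infty$.

We recall the following from \cite[Section 5]{JM12}. If $B$ is a $\QQ$-divisor on $Z$ with snc support and coefficients at most $1$, then
\begin{equation}\label{eq:snc}
v(B)\le A_Z(v)\qquad\text{for all }v\in\Val.
\end{equation}
If equality holds, then $v$ is monomial with respect to the components of $B$ with coefficient $1$, and in particular $v$ is quasi-monomial.

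Fix a model $Y$ on which $\Supp K_Y\cup\Supp L$ is snc. Since $X$ is klt, all coefficients of $K_Y+cL$ are greater than $-1$ when $c$ is large. By \eqref{eq:snc}, there are constants $c,C_0>0$ such that
\begin{equation}\label{eq:compare}
v(L)\le C_0A_Y(v),\qquad A_Y(v)\le C_0\bigl(A(v)+c\,v(L)\bigr)\qquad\text{for all }v\in\Val.
\end{equation}
For any fixed divisor $H$ on $Y$, the effective $\QQ$-divisors $G\sim_\QQ H$ have bounded multiplicities at all points. By Skoda's inequality there is therefore a constant $C_H$ such that
\begin{equation}\label{eq:skoda}
v(G)\le C_HA_Y(v)\qquad\text{for all such $G$ and all }v\in\Val.
\end{equation}

\subsection{Bounded negative valuations}
\begin{defn}[\cite{JW26, Wu26}]
A valuation $w$ is \emph{bounded negative} if there is a constant $C>0$ such that $\dv(f)-Cw(f)L\ge0$ on $\bar X$ for all nonzero $f\in R$.
\end{defn}

Such a valuation is negative on $R\setminus\CC$. The opposite comparison between $-w$ and the pole order is automatic, because $-w(f)\le k\,w(L)$ for $f\in H^0(\bar X,kL)$.

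In the rest of the paper, $v_0$ is a bounded negative valuation with $A(v_0)=-1$. After replacing $L$ by a multiple, we have
\[
\dv(f)+(\deg f)L\ge0\qquad\text{for all nonzero }f\in R.
\]
Thus $R_m\subset H^0(\bar X,mL)$ for $m\in\NN$, and $N_\lambda:=\dim R_\lambda$ is finite for all $\lambda$. Functions of distinct degrees are linearly independent, so
\begin{equation}\label{eq:discrete}
\{\deg f: 0\ne f\in R\}\cap[0,\lambda]\quad\text{is finite for every }\lambda.
\end{equation}
For each valuation $v$ there is an $f\in H^0(\bar X,L)$ with $v(f)=-v(L)$, and it has $\deg f\le v_0(L)$. Hence
\begin{equation}\label{eq:T}
v(L)/v_0(L)\le T(v)\le v(L).
\end{equation}
In particular, $T(v)=0$ exactly when $v$ is centered on $X$. Note also that $T(v_0)=1$.

\subsection{Complements}
Consider a $\QQ$-divisor $D=\frac1q\dv(F)$, with $0\ne F\in R$ and $q$ a positive integer. It makes sense on every normal variety birational to $X$, and $v(D)=v(F)/q$. Its restriction $D|_X$ is effective.

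\begin{defn}
Such a divisor $D$ is a \emph{complement} if $A(v)\ge v(D)$ for all $v\in\Val$. A valuation for which equality holds is an \emph{lc place} of $D$.
\end{defn}

If $V$ is a normal projective variety birational to $X$, then the sub-pair $(V,D-K_V)$ has log discrepancy function $A(v)-v(D)$. So $D$ is a complement if and only if this sub-pair is sub-lc. Its coefficients at infinity may be negative.

We will use three theorems from birational geometry.

\begin{thm}[{\cite[Corollary 1.1.2]{BCHM10}}]\label{bchm}
The log canonical ring of a projective klt pair with rational boundary is finitely generated.
\end{thm}

\begin{thm}[{\cite[Theorem 1.7]{Bir19}}]\label{birkar}
Given $n$ and a finite set $I\subset[0,1]\cap\QQ$, there is a positive integer $q$ with the following property. Let $(V,B)$ be an $n$-dimensional projective lc pair with coefficients in $I$, such that $V$ is of Fano type and $-(K_V+B)$ is nef. Then there is a $\Gamma\ge B$ such that $(V,\Gamma)$ is lc and $q(K_V+\Gamma)\sim0$.
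\end{thm}

\begin{thm}[{\cite[Theorem 4.2]{LXZ22}}]\label{lxz}
Let $V$ be a klt Fano variety, $\pi:(Z,\Sigma)\to V$ a log smooth model, and $v$ a valuation that is monomial with respect to $(Z,\Sigma)$. Assume that $v$ is an lc place of an lc pair $(V,\Gamma)$ with $K_V+\Gamma\sim_\QQ0$. Assume also that $\pi_*^{-1}\Gamma\ge G$ for an effective ample $\QQ$-divisor $G$ on $Z$ whose support contains no stratum of $(Z,\Sigma)$. Let $\cR=\bigoplus_{m\ge0}H^0(V,-mrK_V)$, with $rK_V$ Cartier. Then $\gr_v\cR$ is finitely generated and $\Proj\gr_v\cR$ is klt.
\end{thm}

\section{Uniform approximation}\label{sec:approx}

\subsection{Averages of jumping numbers}
Any two filtrations of a finite-dimensional vector space have a common compatible basis, see \cite[Lemma 3.1]{AZ22}. Among all bases $(f_i)$ of $R_m$, those compatible with $v$ maximize $\sum_iv(f_i)$. Let $(f_i)$ be a basis compatible with $v_0$, and let $F=\prod_if_i$. Then $W_m:=\deg F$ depends only on $m$, and
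\begin{equation}\label{eq:basis}
v(F)/W_m\le S_m(v),
\end{equation}
with equality if the basis is also compatible with $v$.

The limit in \eqref{eq:S} is studied by means of the Okounkov body of $(R_m)_{m\in\NN}$, as in \cite{BJ20} for projective varieties and in \cite[Section 3]{Wu21} for polarized affine cones.

\begin{lem}\label{Sapprox}
There is a number $\vol(v_0)>0$ such that
\[
N_\lambda\sim\vol(v_0)\frac{\lambda^n}{n!},\qquad W_m\sim\frac n{n+1}\,mN_m.
\]
The limit $S(v)$ exists for all $v\in\Val$. For every $\varepsilon>0$ there is an $m_0$ such that
\[
S_m(v)\le S(v)+\varepsilon A_Y(v)\qquad\text{for all $m\ge m_0$ and all }v\in\Val.
\]
\end{lem}

\begin{proof}
For an integer $k\ge v_0(L)$ and all $p$ we have $H^0(\bar X,pL)\subset R_{pk}$. So the graded linear series $R_m\subset H^0(\bar X,mL)$ contains an ample series, and the asymptotics of $N_\lambda$ follow from \cite{LM09}. Those of $W_m$ follow from the formula $W_m=\int_0^m(N_m-N_\lambda)\,d\lambda$.

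Filter $R_m$ by the order of vanishing $v(f)+m\,v(L)$. By \eqref{eq:skoda}, the jumping numbers lie in $[0,mC_LA_Y(v)]$. Let $\tilde S_m(v)$ be their average divided by $m$. The concave transform $G_v$ of this filtration is a concave function on the Okounkov body, with values in $[0,C_LA_Y(v)]$. By \cite[Section 2]{BJ20}, $\tilde S_m(v)$ converges to the mean value $\tilde S(v)$ of $G_v$. Moreover, $\tilde S_m(v)$ is at most the average of $G_v$ over the $N_m$ normalized valuation vectors of $R_m$.

By \cite[Lemma 2.2]{BJ20}, for concave functions with values in $[0,1]$, such an average exceeds the mean value by at most a number $\varepsilon_m\to0$ that is independent of the function. Therefore
\[
\tilde S_m(v)\le\tilde S(v)+\varepsilon_mC_LA_Y(v).
\]
Since $S_m(v)=\frac{mN_m}{W_m}\bigl(\tilde S_m(v)-v(L)\bigr)$ and $v(L)\le C_0A_Y(v)$, the lemma follows.
\end{proof}

\subsection{Maximal growth}
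For an integer $m\ge1$, set
\[
T_m(v)=\frac1m\max_{0\ne f\in R_m}\bigl(-v(f)\bigr).
\]
Then $0\le T_m(v)\le T(v)$, and $\sup_mT_m(v)=T(v)$, as one sees by taking powers of functions. If $m\ge v_0(L)$, then $T_m(v)>0$ for all $v$ centered at infinity. The next estimate uses the method of \cite{ELS03}.

\begin{lem}\label{Tapprox}
There is a constant $C$ such that
\[
T_m(v)\ge T(v)-\frac Cm A_Y(v)\qquad\text{for all $m\ge1$ and all }v\in\Val.
\]
\end{lem}

\begin{proof}
Let $\fb_m\subset\cO_Y$ be the base ideal of $R_m\subset H^0(Y,mL)$. We have $v(\fb_m)=m(v(L)-T_m(v))$, so that $v(\fb_\bullet)=v(L)-T(v)$. The asymptotic multiplier ideals $\cJ_m=\cJ(m\cdot\fb_\bullet)$ satisfy
\[
m\,v(\fb_\bullet)-A_Y(v)\le v(\cJ_m)\le m\,v(\fb_\bullet)\qquad\text{for all }v\in\Val.
\]
The first inequality follows from the definition of multiplier ideals and the second from subadditivity, see \cite{JM12}.

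Let $H$ be very ample on $Y$. By Nadel vanishing and Castelnuovo--Mumford regularity, the sheaf $\omega_Y(mL+(n+1)H)\otimes\cJ_m$ is globally generated \cite[Section 9.4]{Laz04}. As $L$ is big, we can fix $k\in\NN$ and an effective divisor $G$ with $\cO_Y(kL-G)\cong\omega_Y((n+1)H)$. Then
\[
\cO_Y((m+k)L-G)\otimes\cJ_m
\]
is globally generated, and its sections are functions $f\in R$. Each of them satisfies
\[
v_0(f)+(m+k)v_0(L)\ge v_0(\cJ_m)\ge m(v_0(L)-1)-A_Y(v_0).
\]
So $f\in R_{m+k'}$, where $k'=\lceil k\,v_0(L)+A_Y(v_0)\rceil$. Given $v$, global generation provides such an $f$ with
\[
v(f)+(m+k)v(L)=v(\cJ_m)+v(G)\le m(v(L)-T(v))+v(G).
\]
Hence $(m+k')T_{m+k'}(v)\ge mT(v)-v(G)$. Both $T(v)$ and $v(G)$ are bounded by a fixed multiple of $A_Y(v)$, by \eqref{eq:compare}, \eqref{eq:skoda} and \eqref{eq:T}. This gives the estimate for all indices greater than $k'$. For the remaining indices it follows from $T_m\ge0$, after enlarging $C$.
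\end{proof}

\section{The $\alpha$-invariant of a K-semistable valuation}\label{sec:alpha}

\subsection{Valuations centered on $X$}
The definition of K-semistability only involves valuations at infinity. We first extend the inequality to the others, by adapting the proof of the Koll\'ar--Shokurov connectedness theorem \cite[Theorem 5.48]{KM98}.

\begin{prop}\label{interior}
If $v_0$ is K-semistable, then $A(v)\ge S(v)$ also holds for all divisorial valuations $v$ centered on $X$.
\end{prop}

\begin{proof}
Fix rational numbers $0<t<t'<1$. By Lemma \ref{Sapprox} and \eqref{eq:compare}, there is a constant $c'$ such that for $m\gg0$ we have
\begin{equation}\label{eq:nearinfty}
tS_m(v)\le t'A(v)+c'v(L)\qquad\text{for all $v\in\Val$ centered at infinity.}
\end{equation}
Let $F$ be the product of the elements of any basis of $R_m$ compatible with $v_0$, and put $D=t_m\dv(F)$. Here $t_m$ is a rational number with $t^2\le t_mW_m\le t$. We claim that $(X,D|_X)$ is klt.

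Choose a rational $\eta>0$ with $t+\eta\,v_0(L)<1$. Let $Z$ be a model on which the union of the supports of $K_Z$, $D$ and $L$ is snc, and set
\[
B=D-K_Z-\eta L.
\]
Write $\lceil-B\rceil=P-Q'-Q''$, where $P,Q',Q''$ are effective without common components, $Q''$ is supported in $\Supp L$, and $Q'$ has no component in $\Supp L$. The components of $Q'$ are the prime divisors $G\not\subset\Supp L$ with $\ord_G(D)\ge A(G)$. So the claim says that $Q'=0$.

We first show that $Q'$ is disjoint from $\Supp L$. Suppose that a component $G$ of $Q'$ meets a component $E$ of $L$. Apply \eqref{eq:basis} and \eqref{eq:nearinfty} to the monomial valuation along a component of $G\cap E$ with weight $1$ on $G$ and weight $\epsilon>0$ on $E$. Letting $\epsilon\to0$, we get
\[
\ord_G(D)\le t\ord_G(F)/W_m\le t'A(G)<A(G),
\]
which is a contradiction.

Now suppose that $Q'\ne0$. We have $\lceil-B\rceil\sim_\QQ K_Z+\{B\}+\eta L$, and $L$ is big and nef. So $H^1(Z,\cO_Z(\lceil-B\rceil))=0$ by Kawamata--Viehweg vanishing, and the map
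\[
H^0(Z,\cO_Z(P))\to H^0(Q',\cO_{Q'}(P))\oplus H^0(Q'',\cO_{Q''}(P))
\]
is surjective. Let $f$ be a rational function mapping to $(1,0)$. It is nonzero, because $P$ and $Q'$ have no common component. The coefficients of $B$ along the prime divisors of $X$ are nonnegative, so none of these divisors appears in $P$, and $f\in R$.

Away from $Q'$, and hence near the center of $v_0$, we have $\dv(f)\ge\lfloor B\rfloor$. Applying \eqref{eq:snc} to $\{B\}$, we obtain
\begin{align*}
v_0(f)\ge v_0(B)-A_Z(v_0)&=v_0(D)-A(v_0)-\eta\,v_0(L)\\
&\ge-t+1-\eta\,v_0(L)>0.
\end{align*}
This is impossible, since $v_0\le0$ on $R\setminus\{0\}$. The claim is proved.

Given a divisorial valuation $v$ centered on $X$, take the basis to be compatible with $v$ as well. The claim gives $A(v)\ge v(D)\ge t^2S_m(v)$. Now let $m\to\infty$, and then $t\to1$.
\end{proof}

\subsection{A lower bound for $S$}
The next lemma is the analog at infinity of the comparison between the $\alpha$- and $\delta$-invariants in \cite{BJ20}. We prove it with compatible bases, as in \cite{AZ22}.

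\begin{lem}\label{lower}
For all $v\in\Val$ and $g\in R\setminus\CC$,
\[
S(v)+T(v)\ge\frac1n\left(T(v)+\frac{v(g)}{\deg g}\right).
\]
\end{lem}

\begin{proof}
Let $e=\deg g$. Choose a basis $(f_i)$ of $R_m$ compatible with $v_0$ and with the flag
\[
R_m\supset gR_{m-e}\supset g^2R_{m-2e}\supset\cdots.
\]
Let $j_i$ be the largest $j$ with $f_i\in g^jR_{m-je}$, and write $f_i=g^{j_i}h_i$. As $v_0$ is a valuation, $\deg h_i=\deg f_i-j_ie$. Therefore
\[
v(f_i)\ge j_iv(g)-T(v)(\deg f_i-j_ie).
\]
Summing over $i$ and using \eqref{eq:basis}, we find
\[
S_m(v)+T(v)\ge\frac{e\sum_ij_i}{W_m}\left(T(v)+\frac{v(g)}e\right).
\]
By Lemma \ref{Sapprox},
\[
e\sum_ij_i=e\sum_{j\ge1}N_{m-je}\sim\frac{mN_m}{n+1}\sim\frac{W_m}n.
\]
We conclude by letting $m\to\infty$.
\end{proof}

Combining Proposition \ref{interior} and Lemma \ref{lower}, we obtain the following.

\begin{thm}\label{alphabound}
If $v_0$ is K-semistable, then \eqref{eq:alpha} holds with $\alpha=1/n$. \qed
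\end{thm}

\begin{ex}
Let $X=\CC^n$ with its standard volume form, and let $\deg$ be $1/n$ times the usual degree. Then $A(v_0)=-1$, and $v_0$ is K-semistable, since $X_0$ is the flat cone $\CC^n$. For $g=z_1$ and $v=\ord_{\{z_1=0\}}$, inequality \eqref{eq:alpha} reads $1\ge\alpha n$. So the constant $1/n$ cannot be improved.
\end{ex}

\section{Compactifications and complements}\label{sec:complements}

\subsection{Fano compactifications}
We first treat a single divisor at infinity. If $V$ is a compactification of $X$, we write $\bar D$ for the closure of $D|_X$ in $V$.

\begin{lem}\label{compactify}
Let $D$ be a complement such that $(X,D|_X)$ is klt. Let $E$ be a prime divisor on a model, such that $\ord_E$ is bounded negative and is an lc place of $D$. Then $X$ has a klt Fano compactification $V$ with $V\setminus X=E$. The divisor $E$ is $\QQ$-Cartier and ample on $V$, and $(V,E+\bar D)$ is lc.
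\end{lem}

\begin{proof}
Let $Z$ be a model containing $E$, on which the union of the supports of $K_Z$, $D$ and $L$ is snc. Let $E'$ be the sum of the components of $L$ other than $E$. For a small rational $\eta>0$, write
\[
D-K_Z-\eta L=B^+-B^-,
\]
with $B^+$ and $B^-$ effective without common components. All coefficients of $B^+$ are less than $1$: over $X$ because $(X,D|_X)$ is klt, and at infinity because $\eta>0$. Neither $E$ nor any prime divisor of $X$ appears in $B^-$.

Take a general $L'\in|L|$ and rational numbers $0<\epsilon\ll\epsilon'\ll1$. Then
\[
\bigl(Z,\ B^++\eta L'+\epsilon'E'+\epsilon E\bigr)
\]
is a klt pair, and its log canonical divisor is $\QQ$-linearly equivalent to
\[
\Theta=B^-+\epsilon'E'+\epsilon E.
\]
Sections of multiples of $\Theta$ have no poles on $X$, so they lie in $R$. Since $\ord_E$ is bounded negative, the pole order of any $f\in R$ along a component of $E'$ is at most a fixed multiple of its pole order along $E$. If $\epsilon/\epsilon'$ is small enough, it follows that
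\[
H^0(Z,k\Theta)=\{f\in R:\ord_E(f)\ge-k\epsilon\}
\]
for all sufficiently divisible $k$. By Theorem \ref{bchm}, there is a positive integer $p$ such that the normal domain
\[
\cR=\bigoplus_{k\ge0}\{f\in R:\ord_E(f)\ge-kp\}\,\tau^k
\]
is finitely generated by elements of degree one.

Let $V=\Proj\cR$. The complement of the ample Cartier divisor $\{\tau=0\}$ is $X$. The radical of $\tau\cR$ is spanned by the elements $f\tau^k$ with $\ord_E(f)>-kp$. This ideal is prime, so $V\setminus X$ is irreducible. By the definition of $\cR$, the valuation of this prime divisor is $\ord_E$. Thus $V\setminus X=E$, and $pE$ is an ample Cartier divisor.

On $V$ we have $K_V=(A(E)-1)E$ and $D=\bar D+A(E)E$. Hence $D-K_V=E+\bar D$, and $(V,E+\bar D)$ is lc. Since $X$ is klt and $E$ is $\QQ$-Cartier, $V$ is klt. Finally, $A(E)=\ord_E(D)\le0$, so $-K_V$ is ample.
\end{proof}

\subsection{Complements with $v_0$ as an lc place}
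The following proposition is the main step.

\begin{prop}\label{exact}
Assume that \eqref{eq:alpha} holds for some $\alpha\in(0,1]$. Let $g\in R\setminus\CC$, let $s\ge0$ be a rational number with $s\deg g<\alpha$, and put $\Delta=s\dv(g)$. Then there are a complement $D=\frac1q\dv(F)$ and a klt Fano compactification $V$ of $X$, with irreducible ample boundary $E$, such that
\begin{enumerate}[(a)]
\item $D|_X\ge\Delta|_X$;
\item both $v_0$ and $E$ are lc places of $D$.
\end{enumerate}
The integer $q$ depends only on $n$, $l$ and the coefficients of $\Delta|_X$.
\end{prop}

\begin{proof}
Set
\[
A_\Delta(v)=A(v)-v(\Delta),\qquad a=1-s\deg g>0,\qquad\theta=1-\frac{s\deg g}\alpha>0.
\]
Then $A_\Delta(v_0)=-a$. The right-hand side of \eqref{eq:alpha} is nonnegative. So for all divisorial $v$ we have
\begin{equation}\label{eq:twisted}
\begin{split}
A_\Delta(v)+aT(v)&=A(v)+T(v)-s\deg g\left(T(v)+\frac{v(g)}{\deg g}\right)\\
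&\ge\theta\bigl(A(v)+T(v)\bigr)\ge0.
\end{split}
\end{equation}
For $v$ centered on $X$ this gives $A_\Delta(v)\ge\theta A(v)>0$. Thus $(X,\Delta|_X)$ is klt.

\smallskip
\emph{Step 1: the divisors $E_m$.} Let $m\ge v_0(L)$. Choose a model $Z$ that resolves the base ideal of $R_m\subset H^0(\bar X,mL)$, and on which the union of the supports of $K_Z$, $\Delta$ and $L$ is snc. There is an effective $\QQ$-divisor $M$ on $Z$, with the same support as $L$, such that $T_m(v)=v(M)$ for all $v$. The divisors $\dv(h)+mM$, for $0\ne h\in R_m$, form a base point free linear system. Let
\[
c_m=\max_E\frac{-A_\Delta(E)}{T_m(E)}\in\QQ,
\]
where $E$ runs over the components of $L$ on $Z$, and let $E_m$ attain the maximum.

The divisor $\Delta-K_Z-c_mM$ has coefficients less than $1$ over $X$, at most $1$ at infinity, and equal to $1$ along $E_m$. By \eqref{eq:snc}, we have $A_\Delta+c_mT_m\ge0$ on $\Val$. Evaluating at $v_0$, where $0<T_m(v_0)\le1$, we get
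\[
c_m\ge a.
\]
In particular, $A_\Delta(E_m)<0$.

Choose an integer $k>c_m/m$ and general $h_1,\dots,h_k\in R_m$, and put
\[
D_m=\Delta+\frac{c_m}{mk}\dv(h_1\cdots h_k).
\]
Then
\[
D_m-K_Z=(\Delta-K_Z-c_mM)+\frac{c_m}{mk}\sum_{i=1}^k\bigl(\dv(h_i)+mM\bigr).
\]
By Bertini's theorem, $D_m$ is a complement, $E_m$ is an lc place of $D_m$, and $(X,D_m|_X)$ is klt.

\smallskip
\emph{Step 2: uniform convergence to $v_0$.} Let $v_m=\ord_{E_m}/T(E_m)$, so that $T(v_m)=1$. By \eqref{eq:twisted} and the inequality $c_m\ge a$,
\begin{equation}\label{eq:small}
0\le\theta\bigl(A(v_m)+1\bigr)\le a-c_mT_m(v_m)\le a\bigl(1-T_m(v_m)\bigr).
\end{equation}
So $A(v_m)$ is bounded. By \eqref{eq:T} we have $v_m(L)\le v_0(L)$, and hence $A_Y(v_m)$ is bounded by \eqref{eq:compare}. Lemma \ref{Tapprox} now shows that $T_m(v_m)\to1$, and \eqref{eq:small} gives
\begin{equation}\label{eq:Aconv}
A(v_m)\to-1.
\end{equation}
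Put $\varepsilon_m=(A(v_m)+1)/\alpha$, which tends to $0$. Applying \eqref{eq:alpha} to $v_m$ and to an arbitrary nonconstant function, we obtain
\begin{equation}\label{eq:uniform}
(1-\varepsilon_m)\deg f\le-v_m(f)\le\deg f\qquad\text{for all nonzero }f\in R.
\end{equation}
In particular, $\ord_{E_m}$ is bounded negative for $m\gg0$.

\smallskip
\emph{Step 3: bounded complements.} For $m\gg0$, apply Lemma \ref{compactify} to $D_m$ and $E_m$. We get a klt Fano compactification $V_m$ with ample boundary $E_m$. The divisor $\bar\Delta=\Delta-\ord_{E_m}(\Delta)E_m$ is $\QQ$-Cartier on $V_m$, and $\bar\Delta\le\bar D_m$. So the pair $(V_m,E_m+\bar\Delta)$ is lc. Moreover,
\[
-(K_{V_m}+E_m+\bar\Delta)\sim_\QQ-A_\Delta(E_m)E_m
\]
is ample, and the coefficients of $E_m+\bar\Delta$ do not depend on $m$.

By Theorem \ref{birkar}, there are an integer $q$ independent of $m$, which we take divisible by $l$, and lc pairs $(V_m,\Gamma_m)$ such that
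\[
\Gamma_m\ge E_m+\bar\Delta,\qquad q(K_{V_m}+\Gamma_m)=\dv(F_m)
\]
for some rational functions $F_m$. On $X$ we have $\dv(F_m)=q\Gamma_m\ge q\Delta\ge0$, so $F_m\in R$. Thus $\frac1q\dv(F_m)$ is a complement satisfying (a). It has $E_m$ as an lc place, which means that
\[
v_m(F_m)=qA(v_m).
\]

By \eqref{eq:Aconv} and \eqref{eq:uniform}, it follows that $\deg F_m\to q$. By \eqref{eq:discrete}, we must have $\deg F_m=q$ for all $m\gg0$. For such $m$,
\[
v_0(F_m)/q=-1=A(v_0),
\]
so $v_0$ is an lc place as well. We take $F=F_m$, $V=V_m$ and $E=E_m$.
\end{proof}

\section{Finite generation}\label{sec:fg}

\begin{proof}[Proof of Theorem \ref{criterion}]
We may assume that $\alpha\le1$.

(1) Apply Proposition \ref{exact} with $s=0$. We obtain a complement $D_0$ and a klt Fano compactification $V$ with ample boundary $E$. The divisor $\Gamma_0=D_0-K_V=E+\bar D_0$ has the required properties. The equality case of \eqref{eq:snc}, on a log resolution, shows that $v_0$ is quasi-monomial.

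(2) Choose a log smooth model $\pi:(Z,\Sigma)\to V$ with respect to which $v_0$ is monomial. Let $G$ be a general very ample prime divisor on $Z$. It contains no stratum of $(Z,\Sigma)$, and $\pi(G)$ is a prime divisor meeting $X$. Choose a nonzero $g\in R$ vanishing on $\pi(G)\cap X$, and a rational $s>0$ with $s\deg g<\alpha$. By Proposition \ref{exact}, there is a complement $D_1$ which has $v_0$ as an lc place and satisfies $D_1|_X\ge s\dv(g)|_X$.

For rational $u\in(0,1)$, the divisor $D_u=(1-u)D_0+uD_1$ is again a complement with $v_0$ as an lc place. Consider
\[
\Gamma_u=D_u-K_V
\]
on the fixed variety $V$. It is effective on $X$, and its coefficient along $E$ tends to $1$ as $u\to0$. So for small $u$, the pair $(V,\Gamma_u)$ is an lc pair with $K_V+\Gamma_u\sim_\QQ0$. It has $v_0$ as an lc place, and $\pi_*^{-1}\Gamma_u\ge usG$.

For $r$ sufficiently divisible, $-rK_V=pE$ is a Cartier divisor with $p>0$. Let
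\[
\cR=\bigoplus_{m\ge0}\cR_m\tau^m,\qquad\cR_m=H^0(V,mpE)\subset R.
\]
By Theorem \ref{lxz}, $\gr_{v_0}\cR$ is finitely generated and $V_0=\Proj\gr_{v_0}\cR$ is klt. The filtration by order of vanishing on $\cR_m$ differs by a shift from the filtration by the values of $v_0$ on functions. So $\gr_{v_0}\cR_m$ is a subspace of $\gr_{v_0}R$. These subspaces exhaust $\gr_{v_0}R$, and multiplication by the initial form $\bar\tau$ of $\tau$ is the inclusion $\gr_{v_0}\cR_m\subset\gr_{v_0}\cR_{m+1}$. Hence $\gr_{v_0}R$ is the degree zero part of $(\gr_{v_0}\cR)[\bar\tau^{-1}]$. It is therefore finitely generated, and $X_0=\{\bar\tau\ne0\}$ is an open subset of the klt variety $V_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{alphabound}, inequality \eqref{eq:alpha} holds with $\alpha=1/n$. By Theorem \ref{criterion}, $v_0$ is quasi-monomial, $\gr_{v_0}R$ is finitely generated, and $X_0$ is klt. For a finitely generated negative valuation with klt degeneration, \cite[Theorem B]{Wu26} states that $(X_0,\xi_0)$ is K-semistable if and only if $A(v_0)<0$ and $A(v)\ge S(v)$ for all $v$ centered at infinity. These are our hypotheses.
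\end{proof}

\begin{remark}
The proofs of quasi-monomiality and finite generation only need the inequality $A(v)\ge S(v)$ for divisorial valuations at infinity. Indeed, the weight $\epsilon$ in the proof of Proposition \ref{interior} can be taken rational.
\end{remark}

\begin{thebibliography}{BCHM10}

\bibitem[AZ22]{AZ22} H.~Abban and Z.~Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi \textbf{10} (2022), e15.

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~D.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[Bir19]{Bir19} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019).

\bibitem[BJ20]{BJ20} H.~Blum and M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).

\bibitem[BLX22]{BLX22} H.~Blum, Y.~Liu and C.~Xu, \emph{Openness of K-semistability for Fano varieties}, Duke Math. J. \textbf{171} (2022).

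\bibitem[CR21]{CR21} R.~J.~Conlon and F.~Rochon, \emph{New examples of complete Calabi--Yau metrics on $\CC^n$ for $n\ge3$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021).

\bibitem[CS18]{CS18} T.~C.~Collins and G.~Sz\'ekelyhidi, \emph{K-semistability for irregular Sasakian manifolds}, J. Differential Geom. \textbf{109} (2018).

\bibitem[DS17]{DS17} S.~Donaldson and S.~Sun, \emph{Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry, II}, J. Differential Geom. \textbf{107} (2017).

\bibitem[ELS03]{ELS03} L.~Ein, R.~Lazarsfeld and K.~E.~Smith, \emph{Uniform approximation of Abhyankar valuation ideals in smooth function fields}, Amer. J. Math. \textbf{125} (2003).

\bibitem[JM12]{JM12} M.~Jonsson and M.~Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012).

\bibitem[JW26]{JW26} M.~Jonsson and Y.~Wu, \emph{The space of polarized compactifications of an affine variety}, arXiv:2610.21838.

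\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Li18]{Li18} C.~Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. \textbf{289} (2018).

\bibitem[Li19]{YLi19} Y.~Li, \emph{A new complete Calabi--Yau metric on $\CC^3$}, Invent. Math. \textbf{217} (2019).

\bibitem[LM09]{LM09} R.~Lazarsfeld and M.~Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem[LX18]{LX18} C.~Li and C.~Xu, \emph{Stability of valuations: higher rational rank}, Peking Math. J. \textbf{1} (2018).

\bibitem[LXZ22]{LXZ22} Y.~Liu, C.~Xu and Z.~Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. \textbf{196} (2022).

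\bibitem[SZ23]{SZ23} S.~Sun and J.~Zhang, \emph{No semistability at infinity for Calabi--Yau metrics asymptotic to cones}, Invent. Math. \textbf{233} (2023).

\bibitem[Sz\'e19]{Sze19} G.~Sz\'ekelyhidi, \emph{Degenerations of $\CC^n$ and Calabi--Yau metrics}, Duke Math. J. \textbf{168} (2019).

\bibitem[Wu21]{Wu21} Y.~Wu, \emph{Volume and Monge--Amp\`ere energy on polarized affine varieties}, arXiv preprint, 2021.

\bibitem[Wu26]{Wu26} Y.~Wu, \emph{On polarizations of affine Calabi--Yau varieties}, arXiv:2610.32036.

\bibitem[Xu20]{Xu20} C.~Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. \textbf{191} (2020).

\bibitem[XZ25]{XZ25} C.~Xu and Z.~Zhuang, \emph{Stable degenerations of singularities}, J. Amer. Math. Soc. \textbf{38} (2025).

\end{thebibliography}

\end{document}
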